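# Reflected rough differential equations: the sharp uniqueness threshold in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deya, Gubinelli, Hofmanová and Tindel proved that a rough differential equation reflected on the half-line is well posed for drivers of finite $p$-variation with $p<3$. We remove the restriction on $p$ and determine how far the result extends to higher dimensions. In smooth domains, convex polyhedra and Harrison–Reiman orthants, uniqueness holds for every rough path of finite $\psi$-variation provided $\int_0^1\psi(r)r^{-3}dr=\infty$. This covers $p=2$ and the Brownian rough path. If the integral converges, uniqueness can fail even for a scalar driver in a half-plane. Beyond this threshold, we prove path-by-path uniqueness for fractional Brownian noise that is nowhere tangent to a smooth boundary. These results answer three conjectures of Gassiat: two hold and one is false.

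## 1. Introduction

We study the equation
$$dY_t=f(Y_t)\,d\mathbf X_t+dK_t,\qquad Y_0=y_0,\qquad Y_t\in D\subset\mathbb R^d,\qquad t\in[0,T],\tag{1.1}$$
where $K$ acts only at the boundary of $D$.

### 1.1 Setting

We write $g_{s,t}=g_t-g_s$, and $|K|_{s,t}$ for the total variation of $K$ on $[s,t]$. A *control* is a continuous superadditive function $\omega(s,t)\ge0$ that vanishes on the diagonal.

**Drivers.** Fix $p\ge2$ and put $k=\lfloor p\rfloor$. Let $\mathbf X=(\mathbf X^1,\dots,\mathbf X^k)$ be a continuous $p$-rough path over $X:[0,T]\to\mathbb R^m$, assumed weakly geometric if $p\ge3$. Set
$$\|\mathbf X_{s,t}\|=\max_{l\le k}\big(l!\,|\mathbf X^l_{s,t}|\big)^{1/l},\qquad \nu_{s,t}=\sup_{s=t_0<\dots<t_n=t}\Big(\sum_j\|\mathbf X_{t_{j-1},t_j}\|^p\Big)^{1/p}.$$
Then $\nu^p$ is a control. Throughout, the vector fields $f_1,\dots,f_m$ belong to $C_b^{k+1}$. For $p<3$ this is the hypothesis $C_b^3$ of [DGHT]. Viewing vector fields as differential operators, put
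$$\mathcal E_{s,t}(x)=x+\sum_{l=1}^k\sum_{i_1,\dots,i_l}(f_{i_1}\cdots f_{i_l}\mathrm{id})(x)\,\mathbf X_{s,t}^{l;i_1\dots i_l}.$$

**Domains.** The closed set $D$ carries a convex cone $\Gamma(x)$ of reflection directions at each point, with $\Gamma(x)=\{0\}$ in the interior. A *model* is
$$G=\{x:\langle\mathsf n_i,x\rangle\ge0,\ 1\le i\le q\},\qquad \Gamma(x)=\operatorname{cone}\{v_i:\langle\mathsf n_i,x\rangle=0\},$$
of one of two types.

* **(M1)** $G$ has nonempty interior, and $v_i=\mathsf n_i$ are unit vectors. We allow $q=0$.
* **(M2)** $\mathsf n_i=e_i$, $v_i\in\mathbb R^q\times\{0\}$, $\langle e_i,v_i\rangle=1$, and the $q\times q$ matrix $R_{ij}=|\langle e_i,v_j\rangle|\mathbf 1_{i\ne j}$ has spectral radius less than $1$.

We call $(D,\Gamma)$ *admissible* if near each of its points a smooth diffeomorphism carries $D$, and its differential carries $\Gamma$, to a piece of a model. Examples are:

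* convex polyhedra with nonempty interior and normal reflection;
* Harrison–Reiman orthants;
* smooth domains with reflection along any smooth, strictly inward field $v$.

In the last case the chart is the inverse of $(r,\sigma)\mapsto\varphi(\sigma)+r\,v(\varphi(\sigma))$, where $\varphi$ parametrises $\partial D$.

**Solutions.** A pair $(Y,K)$ is *constrained* if $Y$ is continuous and $D$-valued, $K$ is continuous of bounded variation with $K_0=0$, and $\frac{dK}{d|K|}(t)\in\Gamma(Y_t)$ for $|K|$-almost every $t$. As in [Da, DGHT], it is a *solution* of (1.1) if also $Y_0=y_0$ and, for some control $\omega$ and some $\theta>1$,
$$|Y_t-\mathcal E_{s,t}(Y_s)-K_{s,t}|\le\omega(s,t)^\theta\qquad(s\le t).\tag{1.2}$$

### 1.2 Previous results

Deya, Gubinelli, Hofmanová and Tindel [DGHT] proved well-posedness for $D=[0,\infty)$ and $2\le p<3$. Richard, Tanré and Torres [RTT] allowed a moving barrier, and Allan, Liu and Prömel [ALP] allowed jumps. Their uniqueness theorems also require $d=1$ and $p<3$.

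For $d\ge2$, Aida [A1, A2] proved existence for $p<3$ with normal reflection. Falkowski and Słomiński [FS] proved uniqueness in orthants for $p<2$. Gassiat [G] showed that uniqueness fails when $d\ge2$, $m\ge2$ and $p>2$. For one particular linear equation he found the sharp modulus of continuity for uniqueness, and proved almost sure non-uniqueness for fractional Brownian motion with $H<1/2$.

At the end of [G, §2] he conjectured that uniqueness holds for general equations in each of three situations:

* **(G1)** the rough path has Brownian regularity, such as finite $\psi$-variation for a suitable $\psi$;
* **(G2)** the noise is fractional Brownian and the vector fields are suitably non-degenerate;
* **(G3)** the driver is scalar.

I know of no earlier resolution of any of these.

### 1.3 New results

**Theorem 1 (arbitrary roughness).** *Let $p\ge2$ be arbitrary.*

*(a) If $D$ is a model, or is compact and admissible, then (1.1) has a solution. If this solution is unique, $y_0^n\to y_0$, and $\mathbf X^n\to\mathbf X$ in $p$-variation, then any solutions with data $(y_0^n,\mathbf X^n)$ converge to it uniformly.*

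*(b) If $d=1$ and $D$ is a closed interval, the solution is unique. For $D=[0,\infty)$ it is*
$$Y_t=\max\Big\{\phi_{0,t}(y_0),\ \max_{0\le s\le t}\phi_{s,t}(0)\Big\},\tag{1.3}$$
*where $\phi$ is the flow of the unreflected equation. In that case $(y_0,\mathbf X)\mapsto Y$ is locally Lipschitz into $C([0,T])$.*

A *gauge* is a function $\psi:[0,\infty)\to[0,\infty)$, vanishing exactly at $0$, such that $\psi(r)/r^2$ is nondecreasing and $\psi(r)/r^p$ is nonincreasing. The rough path has *finite $\psi$-variation* if $\sum_j\psi(\|\mathbf X_{t_{j-1},t_j}\|)$ is bounded over all partitions. The main result is the following.

**Theorem 2 (uniqueness in every dimension).** *Let $D\subset\mathbb R^d$ be admissible. Suppose $\mathbf X$ has finite $\psi$-variation for a gauge satisfying*
$$\int_0^1\frac{\psi(r)}{r^3}\,dr=\infty.\tag{1.4}$$
*Then (1.1) has at most one solution.*

The choice $\psi(r)=r^2$ covers every $2$-rough path. The choice $\psi(r)=r^2/\log(e^2+1/r)$, with $p=5/2$, covers every rough path with Lévy's modulus
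$$\|\mathbf X_{s,s+h}\|\le C\sqrt{h\log(e+1/h)},$$
since then $\psi(\|\mathbf X_{s,s+h}\|)\le C'h$. The Stratonovich Brownian rough path has this modulus almost surely [FV, Ch. 13], and hence so does the Itô one. Thus (G1) holds, and the Brownian null set is independent of $D$, $f$ and $y_0$.

**Theorem 3 (sharpness, with a scalar driver).** *There is a continuous path $X:[0,T]\to\mathbb R$ with the following properties. For every $p>2$, it has finite $\psi$-variation for every gauge violating (1.4), including $\psi(r)=r^p$. With its canonical lift, the equation in $D=\{y\in\mathbb R^2:y^2\le1\}$ with normal reflection and*
$$f(y^1,y^2)=(y^2,y^1),\qquad y_0=(0,1),$$
*has a continuum of solutions.*

Here superscripts denote coordinates, so $D$ is a half-plane. The solutions stay in $[-1,1]^2$, so $f$ may be cut off to be bounded. Theorem 3 shows that (1.4) is optimal and that (G3) is false.

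A path of finite $p$-variation with $p<2$ lifts canonically to a $2$-rough path, and Young solutions satisfy (1.2). Adding idle coordinates in Theorem 3 therefore completes the classification begun in [G]: **for every $m\ge1$, uniqueness holds for all smooth domains in $\mathbb R^d$, all smooth vector fields and all $p$-rough paths if and only if $d=1$ or $p\le2$.**

The last theorem proves (G2).

**Theorem 4 (non-degenerate fractional noise).** *Let $B$ be an $m$-dimensional fractional Brownian motion with Hurst index $H\in(0,1/2]$. Almost surely, (1.1) has at most one solution, simultaneously for all of the following data:*

* *an exponent $\alpha\in(H/2,H)$ and a $(1/\alpha)$-rough path $\mathbf X$ over $(B_t,t)$ with $\|\mathbf X_{s,t}\|=O(|t-s|^\alpha)$;*
* *a smooth domain $D$ with a smooth, strictly inward reflection field, and a point $y_0\in D$;*
* *fields $f_1,\dots,f_{m+1}$ such that at each point of $\partial D$ at least one of $f_1,\dots,f_m$ is not tangent to $\partial D$.*

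For $H>1/4$ one may take the canonical lift [CQ]. For $H<1/2$, Gassiat's example shows that the last condition cannot be dropped. We do not treat jumps, irregular moving barriers, or general non-smooth convex domains.

**Method and credit.** Reflection acts on the difference of two solutions approximately as a sequence of partial projections. We show that products of projections are stable under perturbations that are small as $2$-rough paths. A difference of size $\varepsilon$ can be followed with only polynomially many steps in $1/\varepsilon$, and this leads to (1.4).

The link between Skorokhod problems and products of projections is classical [DI, KV, LR], and Lemma 3.1 is of Amemiya–Ando type [AA]. The discrete rough estimates follow Davie [Da]. Theorem 3 uses the same matrix as [G], but with a different boundary and no drift. Gassiat's Osgood condition for his example anticipates (1.4).

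## 2. Flows, existence, and dimension one

Unless stated otherwise, constants depend only on $p$, $f$, $(D,\Gamma)$ and an upper bound for $\nu_{0,T}$.

### 2.1 Flows and charts

Write $\|F\|_{\rm Lip}=\sup|F|+\operatorname{Lip}(F)$. We use the following standard facts about unreflected equations; see [Da], [FH, Ch. 8], [FV, Ch. 10] and [BG]. The equation $dy=f(y)d\mathbf X$ generates maps $\phi_{s,t}$ satisfying the flow property and Davie's estimate
$$\|\phi_{s,t}-\mathcal E_{s,t}\|_{\rm Lip}\le C\nu_{s,t}^{k+1}.$$
(Any exponent greater than $p$ would suffice here.) Moreover, $\phi_{s,t}(x)$ is locally Lipschitz in $(x,\mathbf X)$ for the inhomogeneous $p$-variation metric, uniformly in $s,t$.

In particular,
$$\phi_{u,t}\circ\phi_{s,u}=\phi_{s,t},\qquad \|\phi_{s,t}-\mathrm{id}-fX_{s,t}\|_{\rm Lip}\le C\nu_{s,t}^2,\qquad f\in C_b^3,\tag{2.1}$$
and we may replace $\mathcal E$ by $\phi$ in (1.2). We use this as the definition of a solution for any family $\phi$ satisfying (2.1).

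**Lemma 2.1.** *A constrained pair starting at $y_0$ is a solution if and only if*
$$|Y_t-\phi_{s,t}(Y_s)-K_{s,t}|\le C\nu_{s,t}|K|_{s,t}\qquad(s\le t).\tag{2.2}$$
*Solutions on adjacent intervals can be concatenated.*

*Proof.* For a partition $s=u_0<\dots<u_n=t$, put $d_j=Y_{u_j}-\phi_{u_{j-1},u_j}(Y_{u_{j-1}})$. Then
$$Y_t-\phi_{s,t}(Y_s)=\sum_j\big[\phi_{u_j,t}(Y_{u_j})-\phi_{u_j,t}(Y_{u_j}-d_j)\big].$$
Since $\operatorname{Lip}(\phi_{u_j,t}-\mathrm{id})\le C\nu_{s,t}$, we obtain
$$\Big|Y_t-\phi_{s,t}(Y_s)-\sum_jd_j\Big|\le C\nu_{s,t}\sum_j|d_j|.\tag{2.3}$$
For a solution, $\sum_j|d_j-K_{u_{j-1},u_j}|\to0$ as the mesh tends to zero. This gives (2.2). The same argument applies to a concatenation if the partitions contain the junction time. Conversely, $\nu|K|\le(\nu^p+|K|)^{1+1/p}$, and $\nu^p+|K|$ is a control. ∎

After shrinking its domain $U$, a chart $\Psi$ extends to a diffeomorphism of $\mathbb R^d$ that is affine outside a compact set. To see this, cut off the difference between $\Psi$ and its first-order Taylor polynomial on a small ball. Put
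$$\hat\phi_{s,t}=\Psi\circ\phi_{s,t}\circ\Psi^{-1},\qquad\hat f=(D\Psi\,f)\circ\Psi^{-1}.$$
These again satisfy (2.1). Indeed, $u=\phi_{s,t}-\mathrm{id}$ has $\|u\|_{\rm Lip}\le C\nu_{s,t}$, so Taylor's formula gives $\|\Psi\circ(\mathrm{id}+u)-\Psi-D\Psi\,u\|_{\rm Lip}\le C\nu_{s,t}^2$.

For a solution $(Y,K)$, set $\hat Y=\Psi(Y)$ and $\hat K=\int D\Psi(Y)\,dK$. By (2.2),
$$\hat Y_t-\hat\phi_{s,t}(\hat Y_s)=\Psi(Y_t)-\Psi(\phi_{s,t}(Y_s))=\hat K_{s,t}+O\big(\nu_{s,t}|K|_{s,t}+|K|_{s,t}^2\big).$$
The same calculation applies to $\Psi^{-1}$. Hence solutions that stay in $U$ correspond to solutions in a model that stay in $\Psi(U)$.

### 2.2 The models

In (M2), let $\pi=(I-R^{\mathsf T})^{-1}\mathbf 1$, so that $\pi_j=1+\sum_i\pi_iR_{ij}\ge1$. Both models have a vector $\ell$ with $\langle\ell,v_i\rangle\ge1$ for all $i$. In (M1) take a multiple of an interior point, and in (M2) take $(\pi,0)$.

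A measurable choice of coefficients now shows that a pair in a model is constrained exactly when
$$K=\sum_iv_iL^i,\qquad L^i\text{ continuous and nondecreasing},\quad L^i_0=0,\qquad\int\langle\mathsf n_i,Y\rangle\,dL^i=0.\tag{2.4}$$
Moreover, $|K|_{s,t}$ is comparable to $\sum_iL^i_{s,t}$.

**Lemma 2.2.** *In a model, every continuous path $g$ with $g_0\in G$ can be written as $Y-K$ with $(Y,K)$ constrained. Every such pair satisfies $|K|_{s,t}\le C\operatorname{osc}(g;[s,t])$.*

*Proof.* Existence in (M1) is Tanaka's theorem for convex domains [T]. In (M2), as in [HR], the map
$$L\mapsto\Big(\sup_{s\le\cdot}\Big(-g^i_s-\sum_{j\ne i}\langle e_i,v_j\rangle L^j_s\Big)^+\Big)_{i\le q}$$
is a contraction for the norm $\sum_i\pi_i\|L^i\|_\infty$. Its fixed point gives the required pair.

Write $o=\operatorname{osc}(g;[s,t])$. In (M1), $\langle Y_{s,u},dK_u\rangle\le0$, so
$$|Y_{s,t}|^2=|g_{s,t}|^2+2\int_s^t\langle Y_{s,u}+g_{u,t},dK_u\rangle\le o^2+2o|K|_{s,t}.$$
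Also $|K|_{s,t}\le\langle\ell,K_{s,t}\rangle\le|\ell|(|Y_{s,t}|+o)$. Together these give the bound.

In (M2), if $L^i_{s,t}>0$, evaluate the $i$-th coordinate at its last zero in $[s,t]$. This gives $L^i_{s,t}\le o+\sum_jR_{ij}L^j_{s,t}$. Multiply by $\pi_i$ and sum over $i$. ∎

### 2.3 Proof of Theorem 1

**A priori bound.** For a solution in a model, (2.1) and (2.2) give
$$\operatorname{osc}(Y-K;[s,t])\le C\nu_{s,t}(1+|K|_{s,t}).\tag{2.5}$$
By Lemma 2.2,
$$|K|_{s,t}+|Y_{s,t}|\le C\nu_{s,t},\tag{2.6}$$
first when $\nu_{s,t}$ is small, and then for all $s,t$ by subdivision.

Any compact subset of an admissible domain is covered by finitely many charts. There is then $r>0$ such that every ball of radius $r$ centred in that subset lies in one of them. Apply (2.6) in a chart up to the exit time from such a ball. It shows that a solution starting at the centre at time $s$ cannot exit while $\nu_{s,t}$ is below a fixed constant. Thus (2.6) holds in every admissible domain, with $C$ depending also on a compact set containing the range of $Y$.

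**Existence.** In a model, let $u_j=jT/n$. Define $(Y^n,K^n)$ successively on $[u_j,u_{j+1}]$ by applying Lemma 2.2 to the path $t\mapsto\phi_{u_j,t}(Y^n_{u_j})$.

Within one grid interval, $|(Y^n-K^n)_{s,t}|\le C\nu_{s,t}$. When $s$ is a grid point, (2.3) gives (2.2) for every $t\ge s$. Hence (2.5) and (2.6) hold uniformly in $n$.

Along a subsequence, $Y^n$ and the regulators $L^{n,i}$ converge uniformly. Condition (2.4) passes to the limit. So does (2.2), with $\sum_iL^i$ in place of $|K|$. The limit is therefore a solution.

For compact admissible $D$, solve in charts on intervals where $\nu$ is below the fixed constant above. Finitely many such intervals cover $[0,T]$, and we concatenate.

**Stability.** For solutions with convergent data, (2.6) makes $(Y^n,K^n,|K^n|_{0,\cdot})$ equicontinuous. Every limit point is constrained, by (2.4) in charts. By convergence of the flows, it satisfies (2.2) with $\lim|K^n|$ in place of $|K|$. It is therefore a solution. This proves (a).

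**Dimension one.** Let $D=[0,\infty)$. When $\nu_{s,t}$ is small, $\phi_{s,t}$ is increasing, and (2.2) gives
$$Y_t\ge\phi_{s,t}(Y_s)+(1-C\nu_{s,t})K_{s,t}\ge\phi_{s,t}(Y_s).$$
By composition, $\phi_{s,t}$ is increasing and $Y_t\ge\phi_{s,t}(Y_s)$ for all $s\le t$. This proves "$\ge$" in (1.3).

Let $s$ be the last zero of $Y$ in $[0,t]$, or $s=0$ if there is none. Then $K_{s,t}=0$, so $Y_t=\phi_{s,t}(Y_s)$ by (2.2). This proves (1.3), and Lipschitz dependence follows from that of $\phi$.

In any dimension, $Y$ determines $K$: by (1.2), the difference of two candidates has increments bounded by a power greater than $1$ of a control, so it is constant. Finally, uniqueness is a local property, so it holds in every interval. ∎

## 3. Rough perturbations of products of projections

Call a family $P_1,\dots,P_q$ of linear projections of a finite-dimensional normed space $\mathcal V$ *regular* if:

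* **(R1)** $\|P_iz\|<\|z\|$ unless $P_iz=z$;
* **(R2)** $\mathcal V=\big(\bigcap_{i\in S}\operatorname{ran}P_i\big)\oplus\big(\sum_{i\in S}\ker P_i\big)$ for every $S\subset\{1,\dots,q\}$.

In each model, the projections
$$P_iz=z-\langle\mathsf n_i,z\rangle v_i\tag{3.1}$$
form a regular family. In (M1) they are orthogonal projections, and we use the Euclidean norm. In (M2) use $\|z\|=\sum_{i\le q}\pi_i|z_i|+\sum_{i>q}|z_i|$. Then $\|P_jz\|\le\|z\|-|z_j|$, which gives (R1). The matrix $(\langle e_i,v_j\rangle)_{i,j\in S}$ is invertible by weighted diagonal dominance, which gives (R2).

Fix a regular family. In this section constants depend only on that family. Let $E_S$ be the projection onto the first summand in (R2) along the second. Then $E_\emptyset=I$, and
$$E_SP_i=P_iE_S=E_S\quad(i\in S),\qquad E_SE_{S'}=E_{S'}E_S=E_S\quad(S'\subset S).\tag{3.2}$$

**Lemma 3.1.** *There is $\rho\in[1/2,1)$ with the following property. If $\Pi$ is a product of the $P_i$, $i\in S$, in which each occurs at least once, then $\|\Pi y\|\le\rho\|y\|$ for all $y\in\ker E_S$.*

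*Proof.* Otherwise, for some $S$, there are such products $\Pi_n$ and unit vectors $y_n\to y$ in $\ker E_S$ with $\|\Pi_ny_n\|\to1$. Then $\|\Pi_ny\|\to1$. Some $P_i$ with $i\in S$ does not fix $y$. Considering the first factor of $\Pi_n$ that moves $y$, we get
$$\|\Pi_ny\|\le\max\{\|P_iy\|:P_iy\ne y\}<1,$$
a contradiction. ∎

Let $w(a,b)\ge0$ be superadditive on the integers $0\le a\le b\le J$. For $a<b$ there is $j\in(a,b]$ with
$$w(a,j-1)\le\tfrac12w(a,b),\qquad w(j,b)\le\tfrac12w(a,b).\tag{3.3}$$
Indeed, take the first $j$ with $w(a,j)>w(a,b)/2$, or any $j$ if $w(a,b)=0$.

Splitting at $j-1$ and $j$ and inducting on $b-a$ gives the *discrete sewing lemma*: if $|\Xi_{a,b}-\Xi_{a,a'}-\Xi_{a',b}|\le w(a,b)^{3/2}$ for all $a\le a'\le b$, then
$$\Big|\Xi_{a,b}-\sum_{a<j\le b}\Xi_{j-1,j}\Big|\le Cw(a,b)^{3/2}.\tag{3.4}$$

Say that operators $\mu_1,\dots,\mu_J$ on $\mathcal V$ are *controlled by $w$* if
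$$M_{a,b}=\sum_{a<j\le b}\mu_j,\qquad\mathbb M_{a,b}=\sum_{a<i<j\le b}\mu_i\otimes\mu_j$$
satisfy $|M_{a,b}|^2+|\mathbb M_{a,b}|\le w(a,b)$ for all $a\le b$.

The next lemma is the central estimate. Its constants do not depend on the number or order of the projections.

**Lemma 3.2.** *There are $c,C>0$ such that the following holds. Let $(\mu_j)$ be controlled by $w$, and let $T_j\in\{I\}\cup\{P_i:i\in S\}$ for $a<j\le b$. Put*
$$\Phi=T_b(I+\mu_b)\cdots T_{a+1}(I+\mu_{a+1}),\qquad\Pi=T_b\cdots T_{a+1}.$$
*If $w:=w(a,b)\le c$, then*
$$\|\Phi-\Pi\|\le Cw^{1/2},\qquad\|E_S(\Phi-I-M_{a,b})E_S\|\le Cw.\tag{3.5}$$

*Proof.* We induct on $|S|$, adjusting $c$ and $C$ at each of the finitely many stages.

**The case $S=\emptyset$.** Put $F_{a,b}=I+M_{a,b}+\sum_{a<i<j\le b}\mu_j\mu_i$. We show by induction on $b-a$ that $\|\Phi-F_{a,b}\|\le\Lambda w^{3/2}$ for a suitable $\Lambda$. This implies (3.5).

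For $b-a\le1$ the difference is zero. Otherwise choose $j$ as in (3.3). Multiplying out gives
$$\|F_{j,b}(I+\mu_j)F_{a,j-1}-F_{a,b}\|\le C_1w^{3/2}.$$
If $\Lambda c\le1$, the induction hypothesis on the two outer intervals yields
$$\|\Phi-F_{a,b}\|\le\big((1+C_2\sqrt c)^2\,2^{-1/2}\Lambda+C_1\big)w^{3/2},$$
with $C_1,C_2$ independent of $\Lambda$. Take $\Lambda=10C_1$ and then $c$ small.

**The inductive step.** Write $E=E_S$. Divide $(a,b]$ into consecutive blocks, ending each block as soon as every $P_i$, $i\in S$, has occurred in it. The last block may be incomplete. Let $\Phi_l,\Pi_l,M_l,w_l$ be the quantities belonging to block $l$, for $1\le l\le n$. Then $\sum_lw_l\le w$.

In a complete block, the final projection occurs nowhere else. Replace it by $I$, apply the induction hypothesis for a proper subset of $S$, and then restore it using (3.2). The induction hypothesis applies directly to an incomplete block. In both cases,
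$$\|\Phi_l-\Pi_l\|\le Cw_l^{1/2},\qquad\|E(\Phi_l-I-M_l)E\|\le Cw_l.$$

Let $U_l$ be the ordered product of the operators $I+E\mu_jE$ over block $l$. The sequence $(E\mu_jE)$ is controlled by $Cw$, so the case $S=\emptyset$ applies to it. It shows that all products $U_l\cdots U_{l'}$ over consecutive blocks are bounded, and that
$$\|E\Phi_lE-U_lE\|\le Cw_l,\qquad U_n\cdots U_1=I+EM_{a,b}E+O(w).\tag{3.6}$$

Fix $z_0\in\mathcal V$ and define
$$z_l=\Phi_lz_{l-1},\qquad x_l=Ez_l,\qquad y_l=z_l-x_l,\qquad z^*=\max_l\|z_l\|.$$
Since $E\Pi_l=\Pi_lE=E$, we have
$$
\begin{aligned}
x_l&=U_lx_{l-1}+e_l,&&\|e_l\|\le C\big(w_lz^*+w_l^{1/2}\|y_{l-1}\|\big),\\
y_l&=\Pi_ly_{l-1}+e'_l,&&\|e'_l\|\le Cw_l^{1/2}z^*,\quad e_l'\in\ker E.
\end{aligned}
$$
Put $\tilde y_l=y_l-\Pi_l\cdots\Pi_1y_0$. Lemma 3.1 applies to every block except possibly the last. Hence
$$\|\Pi_l\cdots\Pi_1y_0\|\le2\rho^l\|y_0\|,\qquad\|\tilde y_l\|\le Cz^*\sum_{l'\le l}\rho^{l-l'}w_{l'}^{1/2}.$$
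Young's convolution inequality, followed by Cauchy–Schwarz, gives
$$\sum_l\|\tilde y_l\|^2\le C(z^*)^2w,\qquad\sum_l\|e_l\|\le C\big(z^*w+w^{1/2}\|y_0\|\big).$$
By variation of constants,
$$\|x_l-U_l\cdots U_1x_0\|\le C\big(z^*w+w^{1/2}\|y_0\|\big).\tag{3.7}$$
It follows that $z^*\le C\|z_0\|+Cw^{1/2}z^*$. For small $c$, therefore, $z^*\le C\|z_0\|$.

Now $(\Phi-\Pi)z_0=x_n-x_0+\tilde y_n=O(w^{1/2}\|z_0\|)$, which is the first estimate in (3.5). The second follows from (3.6) and (3.7) on taking $z_0\in\operatorname{ran}E$, so that $y_0=0$. ∎

We need a version with partial projections onto slightly shifted subspaces. Call
$$z\mapsto(1-\vartheta)z+\vartheta(P_iz+h),\qquad\vartheta\in[0,1],\quad h\in\ker P_i,$$
a *relaxed projection with shift $h$*.

**Corollary 3.3.** *There are $c,C>0$ such that the following holds. Let $(\mu_j)$ be controlled by $w$, with $w(0,J)\le c$. Suppose*
$$z_j=\Theta_j\big((I+\mu_j)z_{j-1}+r_j\big),$$
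*where each $\Theta_j$ is a finite composition of relaxed projections. Let $\Sigma$ be the sum of the squared norms of all their shifts. Then*
$$\|z_J\|\le C\Big(\|z_0\|+\Sigma^{1/2}+\sum_j\|r_j\|\Big).$$

*Proof.* With all other data fixed, $z_J$ is affine in each parameter $\vartheta$. By convexity we may assume that every $\vartheta$ is $0$ or $1$. Discard the maps with $\vartheta=0$.

On $\mathcal V\oplus\mathbb R$, with norm $\|z\|+|\zeta|$, the family $\hat P_i=P_i\oplus1$ is regular. Fix $\sigma>0$ and put $\beta_h(z,\zeta)=(\zeta h/\sigma,0)$. On the hyperplane $\zeta=\sigma$, the map $z\mapsto P_iz+h$ is represented by
$$(I+\beta_h)\hat P_i(I-\beta_h).$$
Apart from the errors $(r_j,0)$, the evolution is therefore a product as in Lemma 3.2. Its sequence of perturbations is obtained from $(\mu_j\oplus0)$ by inserting adjacent pairs $-\beta_h,\beta_h$.

Consider an index interval of this new sequence, and let $(a,b]$ be the original indices it contains. A complete pair contributes $0$ to $M$ and $-\beta_h\otimes\beta_h$ to $\mathbb M$, because its cross terms with other entries cancel. At most two pairs are cut, one at each end. Hence the new sequence is controlled by
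$$C\Big(w(a,b)+\sum\|\beta_h\|^2\Big),$$
where the sum runs over the inserted entries in the interval. This function is superadditive, and its total is at most $C(c+2\Sigma/\sigma^2)$.

Take any $\sigma>(\Sigma/c)^{1/2}$. For small $c$, Lemma 3.2 bounds all partial products. Variation of constants gives $\|z_J\|\le C(\|z_0\|+\sigma+\sum_j\|r_j\|)$. Let $\sigma\downarrow(\Sigma/c)^{1/2}$. ∎

## 4. A uniqueness criterion

Theorems 2 and 4 both follow from the next result. It says that only the roughness between visits to the boundary matters.

**Theorem 4.1.** *Let $p\ge2$, let $D$ be admissible, and let $(Y,K)$ and $(\tilde Y,\tilde K)$ solve (1.1). Put*
$$Z=\{t:Y_t\in\partial D\text{ or }\tilde Y_t\in\partial D\}.$$
*Suppose that, for a gauge satisfying (1.4),*
$$\sup\Big\{\sum_j\psi(\nu_{t_{j-1},t_j}):t_0<\dots<t_n\text{ in }Z\Big\}<\infty.\tag{4.1}$$
*Then the two solutions coincide.*

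It suffices to show that solutions which agree at some time agree for a short time afterwards. Take that time as the origin and pass to a chart. We may then assume that $D$ is a model and that $\phi$ satisfies (2.1). In the notation of (2.4), put
$$\Delta=Y-\tilde Y,\qquad\kappa=\sum_i(L^i+\tilde L^i).$$
Shrink $T$ so that $\nu_{0,T}^p+\kappa_{0,T}<1$ and $\operatorname{Lip}(\phi_{s,t})\le2$ for all $s,t$. Add $0$ and $T$ to the closed set $Z$; this preserves (4.1).

**Proposition 4.2.** *There are $c_0>0$ and $C_0\ge1$ with the following property. Let $s<t$ belong to $Z$, let $N\ge1$ be an integer, and let $\varepsilon\ge\sup_{[s,t]}|\Delta|$. Put*
$$Q=\kappa_{s,t}+\sup\Big\{\sum_{j=1}^n\nu_{t_{j-1},t_j}^2:\ n\le2N,\ t_0<\dots<t_n\text{ in }Z\cap[s,t]\Big\}.$$
*If $Q\le c_0$, then*
$$|\Delta_t|\le C_0\big(|\Delta_s|+\varepsilon Q^{1/2}+N^{-1/p}\big).$$

*Proof.* We may assume $Q\le1$.

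**Step 1: the partition.** Divide $[s,t]$ into at most $N$ intervals on each of which $\nu^p+\kappa\le1/N$. Replace each division point by its nearest points of $Z$ on the left and on the right, keeping it if it lies in $Z$. This gives points $s=t_0<\dots<t_J=t$ of $Z$, with $J\le2N$.

Each new interval either lies in an old one or has no point of $Z$ in its interior. Write $\nu_j=\nu_{t_{j-1},t_j}$ and $\kappa_j=\kappa_{t_{j-1},t_j}$. Then
$$\kappa_j>0\quad\Longrightarrow\quad\nu_j\le N^{-1/p}\ \text{ and }\ \kappa_j\le N^{-1}.\tag{4.2}$$

**Step 2: linearisation.** For $x\in\mathbb R^m$ define the matrix
$$A_ux=\sum_lx^l\int_0^1Df_l(\tilde Y_u+\lambda\Delta_u)\,d\lambda.$$
By (2.1) and (2.2), for $s\le u\le u'\le t$,
$$\Delta_{u'}=(I+A_uX_{u,u'})\Delta_u+\sum_i(L^i-\tilde L^i)_{u,u'}\,v_i+O\big(\varepsilon\nu_{u,u'}^2+\nu_{u,u'}\kappa_{u,u'}\big).\tag{4.3}$$
Put $\mu_j=A_{t_{j-1}}X_{t_{j-1},t_j}$ and $\lambda^i_j=(L^i-\tilde L^i)_{t_{j-1},t_j}$. By (4.2) and (4.3),
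$$\Delta_{t_j}=(I+\mu_j)\Delta_{t_{j-1}}+r_j+\sum_i\lambda_j^iv_i,\qquad\sum_j|r_j|\le C(\varepsilon Q+N^{-1/p}).\tag{4.4}$$

**Step 3: the sequence $(\mu_j)$ is controlled.** Let $w(a,b)$ be $\kappa_{t_a,t_b}$ plus the maximum of $\sum\nu^2$ over subpartitions of $\{t_a,\dots,t_b\}$. This function is superadditive, and $w(0,J)\le Q$. In this step, a subscript $a$ stands for the time $t_a$. By Chen's relation,
$$\mathbb S_{a,b}:=\sum_{a<i<j\le b}X_{i-1,i}\otimes X_{j-1,j}=\mathbf X^2_{a,b}-\sum_{a<j\le b}\mathbf X^2_{j-1,j}=O(w(a,b)).$$

The path $A$ is a $C_b^2$ function of $(Y,\tilde Y)$. Also $Y_{a,b}=f(Y_a)X_{a,b}+O(w(a,b))$, and likewise for $\tilde Y$. Taylor's formula therefore gives a bounded Lipschitz function $A'$ of $(Y,\tilde Y)$ with
$$A_{a,b}=A'_aX_{a,b}+O(w(a,b)),\qquad A'_{a,b}=O(w(a,b)^{1/2}).$$
Put $\Xi_{a,b}=A_aX_{a,b}+A'_a\mathbb S_{a,b}$. Then $\Xi_{j-1,j}=\mu_j$, and
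$$\Xi_{a,b}-\Xi_{a,a'}-\Xi_{a',b}=-(A_{a,a'}-A'_aX_{a,a'})X_{a',b}-A'_{a,a'}\mathbb S_{a',b}=O(w(a,b)^{3/2}).$$
By (3.4), $M_{a,b}=A_aX_{a,b}+O(w(a,b))$.

Next put $\Xi_{a,b}=M_{0,a}\otimes M_{a,b}+(A_a\otimes A_a)\mathbb S_{a,b}$. The corresponding defect is
$$A_aX_{a,a'}\otimes A_aX_{a',b}-M_{a,a'}\otimes M_{a',b}-(A\otimes A)_{a,a'}\mathbb S_{a',b}=O(w(a,b)^{3/2}).$$
So (3.4) gives $\mathbb M_{a,b}=(A_a\otimes A_a)\mathbb S_{a,b}+O(w(a,b)^{3/2})$. Thus $(\mu_j)$ is controlled by $Cw$.

**Step 4: reflection acts by relaxed projections.** Put $\eta_j=\varepsilon\nu_j+\kappa_j$. In (4.4), add the vectors $\lambda_j^iv_i$ one at a time. By (4.3), every intermediate vector $z$ is within $C\eta_j$ of $\Delta_u$ for all $u\in[t_{j-1},t_j]$.

Consider the step $z\mapsto z+\lambda v_i$ with $\lambda=\lambda_j^i>0$. Then $L^i$ increases on $[t_{j-1},t_j]$, so $\langle\mathsf n_i,Y_u\rangle=0$ for some $u$ in this interval. At that time $\langle\mathsf n_i,\Delta_u\rangle\le0$. Hence $\langle\mathsf n_i,z\rangle\le C\eta_j$. Set
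$$\xi=\max\{\langle\mathsf n_i,z\rangle+\lambda,0\},\qquad\vartheta=\frac{\lambda}{\xi-\langle\mathsf n_i,z\rangle}.$$
Then $|\xi|\le C\eta_j$ and $0<\vartheta\le1$. With $P_i$ as in (3.1),
$$z+\lambda v_i=(1-\vartheta)z+\vartheta(P_iz+\xi v_i).$$
If $\lambda<0$, argue with $\tilde L^i$ and replace the maximum by a minimum. If $\lambda=0$, there is nothing to do.

Thus (4.4) has the form required by Corollary 3.3. By (4.2),
$$\Sigma\le C\sum_j\eta_j^2\le C(\varepsilon^2Q+N^{-1}).$$
Since $N^{-1/2}\le N^{-1/p}$, the corollary proves the proposition. ∎

**Proof of Theorem 4.1.** Suppose $\Delta\not\equiv0$. For a time $u$, let $u'=\max(Z\cap[0,u])$. Both solutions follow $\phi$ on $[u',u]$ by (2.2), so $|\Delta_u|\le2|\Delta_{u'}|$. In particular, $\Delta$ does not vanish identically on $Z$.

Put $\varepsilon_n=(8C_0)^{-n}$. For large $n$ define
$$\tau_n=\min\{t\in Z:|\Delta_t|\ge\varepsilon_n\}.$$
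The preceding bound and continuity give $\sup_{[0,\tau_n]}|\Delta|\le2\varepsilon_n$. Hence $0<\tau_{n+1}<\tau_n$.

Put $\delta_n=\varepsilon_n^{2p}$ and $N_n=\lceil1/\delta_n\rceil$. Let $Q_n$ be the quantity in Proposition 4.2 for $[\tau_{n+1},\tau_n]$ and $N_n$. If $Q_n\le c_0$, then
$$\varepsilon_n\le\tfrac14\varepsilon_n+2C_0\varepsilon_nQ_n^{1/2}+C_0\varepsilon_n^2.$$
So there is $c_1>0$ such that $Q_n\ge c_1$ for all large $n$.

Let $V_n$ be the supremum in (4.1) restricted to $Z\cap[\tau_{n+1},\tau_n]$. Then $\sum_nV_n<\infty$. Since $\psi(r)/r^2$ is nondecreasing,
$$r^2\le\delta_n^2+\frac{\delta_n^2}{\psi(\delta_n)}\psi(r)\qquad(r\ge0).$$
Consequently
$$c_1\le\kappa_{\tau_{n+1},\tau_n}+2N_n\delta_n^2+\frac{\delta_n^2}{\psi(\delta_n)}V_n.$$
The first two terms tend to zero, so $\sum_n\psi(\delta_n)/\delta_n^2<\infty$. On the other hand,
$$\int_{\delta_{n+1}}^{\delta_n}\frac{\psi(r)}{r^3}\,dr\le2p\log(8C_0)\,\frac{\psi(\delta_n)}{\delta_n^2}.$$
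This contradicts (1.4). Thus $Y=\tilde Y$, and hence $K=\tilde K$. ∎

**Proof of Theorem 2.** If $r^p=\sum_jr_j^p>0$, then $\psi(r_j)\ge\psi(r)r_j^p/r^p$, so $\psi(r)\le\sum_j\psi(r_j)$. Gauges are continuous, by their two monotonicity properties. Therefore $\psi(\nu_{s,t})$ is at most the $\psi$-variation of $\mathbf X$ on $[s,t]$. That variation is superadditive, so (4.1) holds for any $Z$. ∎

## 5. Proof of Theorem 3

We construct the example on $[0,1/16]$; time can then be rescaled. The function
$$g(x)=2\operatorname{artanh}x-x,\qquad g'(x)=\frac{1+x^2}{1-x^2},$$
is an increasing bijection from $(-1,1)$ to $\mathbb R$. For $j\ge16$ put
$$a_j=2j^{-1/2},\qquad d_j=a_j+g(a_{j+1}),\qquad I_j=\Big[\frac1{j+1},\frac1j\Big].$$
Then $d_j$ decreases to zero, and $d_j\le6j^{-1/2}$.

**The driver.** Let $X$ be continuous with $X_0=0$, and affine on $I_j$ with increment $(-1)^jd_j$. The alternating series test shows that this defines $X$, and that $X([0,1/j])$ has length $d_j$.

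In any partition, consider the intervals whose right endpoint lies in $(\frac1{j+1},\frac1j]$. At most one of them is not contained in $I_j$, and it contributes at most $\psi(d_j)$ to the $\psi$-variation. The others together contribute at most $\psi(d_j)$, because $\psi$ is superadditive. So the $\psi$-variation is at most $2\sum_j\psi(6j^{-1/2})$. By the integral test, this is finite whenever (1.4) fails.

**A family of sequences.** Put $\epsilon_j=1/(j(j+1))$. Choose any $x_{16}$ with $|x_{16}-a_{16}|\le\epsilon_{16}$, and define
$$x_{j+1}=g^{-1}(d_j-x_j).\tag{5.1}$$
We claim that $|x_j-a_j|\le\epsilon_j$ for all $j$. Suppose this holds for $j$. By (5.1),
$$g(x_{j+1})-g(a_{j+1})=-(x_j-a_j).$$
Since $g'\ge1$, we have $|x_{j+1}-a_{j+1}|\le\epsilon_j$. In particular, both numbers are at least $(j+1)^{-1/2}$. Between them, therefore, $g'\ge(j+2)/j$. This improves the bound to
$$|x_{j+1}-a_{j+1}|\le\frac j{j+2}\epsilon_j=\epsilon_{j+1},$$
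which proves the claim. For $j\ge16$,
$$a_j-a_{j+1}\ge(j+1)^{-3/2}>\frac2{j(j+2)}=\epsilon_j+\epsilon_{j+1}.$$
So $(x_j)$ lies in $(0,1)$ and decreases strictly to zero.

**The solutions.** With $K=-Le_2$, the equation reads
$$dY^1=Y^2\,dX,\qquad dY^2=Y^1\,dX-dL,\qquad Y^2\le1.$$
On $I_j$, put $\sigma=(-1)^j$ and start from $(-\sigma x_{j+1},1)$. By (5.1),
$$d_j=2\operatorname{artanh}x_{j+1}+(x_j-x_{j+1}).$$
Split the motion of $X$ on $I_j$ into two phases of these lengths.

1. In the first phase, keep $L$ constant and put
$$Y=\sqrt{1-x_{j+1}^2}\,(\sinh u,\cosh u),\qquad du=dX,$$
where $u$ runs from $-\sigma\operatorname{artanh}x_{j+1}$ to $\sigma\operatorname{artanh}x_{j+1}$. The path stays in $D$ and arrives at $(\sigma x_{j+1},1)$.
2. In the second phase, put $Y^2=1$, $dY^1=dX$ and $dL=Y^1\,dX$. Both $Y^1$ and $dX$ have sign $\sigma$, so $dL\ge0$. The path arrives at $(\sigma x_j,1)$, and $L$ increases by $(x_j^2-x_{j+1}^2)/2$.

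The endpoint is the starting point prescribed for $I_{j-1}$. The pieces therefore form a constrained pair, which extends continuously to time zero with $Y_0=(0,1)$ and $L_0=0$.

Let $A=\begin{pmatrix}0&1\\1&0\end{pmatrix}$. For $0<s\le t$, Duhamel's formula gives
$$Y_t=e^{AX_{s,t}}Y_s+\int_s^te^{AX_{u,t}}\,dK_u.$$
By continuity this also holds for $s=0$. The term $\mathcal E_{s,t}(Y_s)$ is the Taylor polynomial of degree $k$ of $e^{AX_{s,t}}Y_s$. So the left side of (1.2) is $O(\nu_{s,t}^{k+1}+\nu_{s,t}|K|_{s,t})$, and $(Y,K)$ is a solution.

Finally, $Y_{1/16}=(x_{16},1)$, so different choices of $x_{16}$ give different solutions. ∎

## 6. Proof of Theorem 4

We show that every solution, adapted or not, meets the boundary on a thin set of times. For a scalar path $x$, an interval $I=[s,s+h]$ and $\delta>0$, define the set of near-record times
$$\mathcal R(x,I,\delta)=\Big\{t\in I:x_t\ge\max_{[s,t]}x-\delta\Big\}.$$
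The exact record set of fractional Brownian motion has Hausdorff dimension $H$ [BCSW]. We need a quantitative bound that is uniform over directions, and we prove it directly.

**Lemma 6.1.** *Let $b$ be a scalar fractional Brownian motion. For $\epsilon\in(0,1)$, $r\ge1$ and $0<\eta\le h=|I|$,*
$$\big\|\operatorname{Leb}\mathcal R(b,I,\eta^H)\big\|_{L^r}\le C_{H,r,\epsilon}\,\eta\,(h/\eta)^{H+\epsilon}.$$

*Proof.* By the spectral representation and Parseval's identity on $[-\pi,\pi]$,
$$\operatorname{Var}\Big(\sum_{j=1}^nc_jb_j\Big)=c_H\int_{\mathbb R}\Big|\sum_jc_j(e^{\mathrm ijx}-1)\Big|^2\frac{dx}{|x|^{1+2H}}\ge\sigma^2\sum_jc_j^2,$$
where $\sigma>0$ does not depend on $n$. We may therefore realise $(b_j)_{1\le j\le n}$ as $b'_j+\sigma\zeta_j$, where the $\zeta_j$ are independent standard normal variables, independent of the Gaussian vector $b'$.

Put $\mathcal F_j=\sigma(b',\zeta_1,\dots,\zeta_j)$ and $b_j^*=\max_{0\le i\le j}b_i$. Define
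$$F_j^\pm=\{b_j\ge b_{j-1}^*\pm1\},\qquad p_j^\pm=\mathbb P(F_j^\pm\mid\mathcal F_{j-1}),\qquad U^\pm=\sum_{j=1}^n\mathbf 1_{F_j^\pm},\qquad V^\pm=\sum_{j=1}^np_j^\pm.$$
The standard normal tail $\bar\Phi$ satisfies $\bar\Phi(a)\le C_\epsilon\bar\Phi(a+2/\sigma)^{1-\epsilon}$ for all real $a$. Hence
$$p_j^-\le C(p_j^+)^{1-\epsilon}\le Cn^\epsilon(p_j^++1/n),\qquad\text{so}\qquad V^-\le Cn^\epsilon(V^++1).$$

For $x\in[0,1]$ we have $1+(e-1)x\le e^{2x}$ and $1-(1-e^{-1})x\le e^{-x/2}$. Successive conditioning therefore gives, for either sign,
$$\mathbb Ee^{U-2V}\le1,\qquad\mathbb Ee^{V/2-U}\le1.$$
Thus $\|U\|_{L^r}\le2\|V\|_{L^r}+C_r$ and $\|V\|_{L^r}\le2\|U\|_{L^r}+C_r$.

Each event $F_j^+$ raises the running maximum by at least $1$. So $U^+\le b_n^*$, and $\|U^+\|_{L^r}\le Cn^H$. Combining these estimates gives $\|U^-\|_{L^r}\le Cn^{H+\epsilon}$.

Finally,
$$\operatorname{Leb}\mathcal R(b,[0,n],1)=\int_0^1\#\{0\le j<n:u+j\in\mathcal R(b,[0,n],1)\}\,du.$$
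The integrand is at most $1+U^-$, computed for the fractional Brownian motion $b_{u+\cdot}-b_u$. Minkowski's inequality bounds the $L^r$ norm of the integral by $Cn^{H+\epsilon}$. Take $n=\lceil h/\eta\rceil$ and use self-similarity and stationarity of increments. ∎

For $\beta>1$ put $h_l=2^{-\beta^l}$. Let $\mathcal D_l$ be the family of intervals $[jh_l,(j+1)h_l]$, $j\ge0$, that meet $[0,T]$.

**Lemma 6.2.** *Fix $\beta>1$ and $\gamma>H$. Almost surely the following holds for all large $l$. For every $I\in\mathcal D_l$ and every unit vector $e\in\mathbb R^m$, the set $\mathcal R(\langle e,B\rangle,I,h_{l+1}^H)$ meets at most $(h_l/h_{l+1})^\gamma$ intervals of $\mathcal D_{l+1}$.*

*Proof.* Write $h=h_l$, $h'=h^\beta$ and $\eta=h'h^{-\epsilon}$, where $0<\epsilon<\beta-1$ is small. Choose an $h'$-net of the unit sphere whose size is polynomial in $1/h$. Apply Lemma 6.1 with large $r$, Markov's inequality and the Borel–Cantelli lemma. Almost surely, for large $l$,
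$$\operatorname{Leb}\mathcal R(\langle e',B\rangle,I,\eta^H)\le h^{-\epsilon}\eta(h/\eta)^{H+\epsilon}\tag{6.1}$$
for all $I\in\mathcal D_l$ and all $e'$ in the net.

On $[0,T+1]$, the path $B$ is Hölder continuous of every order below $H$. Its modulus of continuity at $h'$ is therefore $o(\eta^H)$. So are $(h')^H$ and $h'\sup|B|$. Given $e$, choose a net point $e'$ within distance $h'$. For large $l$, uniformly in $e$ and $I$, the $h'$-neighbourhood in $I$ of $\mathcal R(\langle e,B\rangle,I,(h')^H)$ is then contained in the set in (6.1).

If $\mathcal R(\langle e,B\rangle,I,(h')^H)$ meets $J$ intervals of $\mathcal D_{l+1}$, it contains at least $J/2$ points at mutual distance at least $h'$. Its neighbourhood thus has measure at least $Jh'/4$. By (6.1),
$$J\le4h^{-2\epsilon}(h/h')^{H+\epsilon}.$$
For small $\epsilon$ and large $l$, this is at most $(h/h')^\gamma$. ∎

**Proof of Theorem 4.** Work on the event where Lemma 6.2 holds for all rational $\beta>1$ and $\gamma>H$. This event depends only on $B$. Fix data as in the theorem, and choose such rationals with $\beta\gamma<2\alpha$.

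Let $(Y,K)$ be a solution, and put $Z_Y=\{t:Y_t\in\partial D\}$. Constants may now depend on this solution. We have $\nu_{s,t}\le C|t-s|^\alpha$, so (2.6) gives
$$|Y_{s,t}|+|K|_{s,t}\le C|t-s|^\alpha.$$

Let $l$ be large and write $h=h_l$. Suppose $I\in\mathcal D_l$ contains a time $r\in Z_Y$, and let $\mathsf n$ be the inward unit normal at $Y_r$. Take $t\in I\cap Z_Y$ and $u\in I$ with $u\le t$. We have three facts.

* The boundary is smooth, $Y_t\in\partial D$, $Y_u\in D$, and both points are within $Ch^\alpha$ of $Y_r$. Hence $\langle\mathsf n,Y_{u,t}\rangle\le Ch^{2\alpha}$.
* The reflection field is continuous and strictly inward. Hence $\langle\mathsf n,K_{u,t}\rangle\ge0$.
* By (2.1) and (2.2), $Y_{u,t}=f(Y_r)X_{u,t}+K_{u,t}+O(h^{2\alpha})$.

The drift contributes $O(h)$, which is $O(h^{2\alpha})$. Put $\xi=(\langle\mathsf n,f_i(Y_r)\rangle)_{i\le m}$. The three facts give
$$\langle\xi,B_{u,t}\rangle\le Ch^{2\alpha}.$$
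By non-degeneracy and compactness, $|\xi|$ is bounded below. Since $\beta H<2\alpha$, we obtain, for large $l$ and $e=-\xi/|\xi|$,
$$Z_Y\cap I\subset\mathcal R(\langle e,B\rangle,I,h_{l+1}^H).$$

Let $N_l$ be the number of intervals of $\mathcal D_l$ that meet $Z_Y$. Lemma 6.2 gives $N_{l+1}\le N_l(h_l/h_{l+1})^\gamma$ for large $l$. Hence $N_l\le Ch_l^{-\gamma}$. The same bound holds for the union $Z$ of the contact sets of two solutions.

Let $t_0<\dots<t_n$ lie in $Z$. The intervals $[t_{j-1},t_j]$ with length in $(h_{l+1},h_l]$ have left endpoints more than $h_{l+1}$ apart. There are therefore at most $Ch_{l+1}^{-\gamma}$ of them. At most $2T$ intervals are longer than $h_0=1/2$. Consequently
$$\sum_j\nu_{t_{j-1},t_j}^2\le C\sum_j|t_j-t_{j-1}|^{2\alpha}\le C+C\sum_lh_l^{2\alpha-\beta\gamma}<\infty,$$
uniformly in the sequence. Theorem 4.1 with $\psi(r)=r^2$ shows that the two solutions coincide. ∎
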